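\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\baselineskip=18pt

\title[Attracting cycles for H\'enon maps]{On the existence of
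attracting cycles for hyperbolic H\'enon maps with connected Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every dissipative hyperbolic complex H\'enon map with
connected Julia set has an attracting cycle, in every degree and with
no smallness assumption on the Jacobian. More precisely, either the
Julia set is a solenoid and the interior of $K^{+}$ is the basin of one
attracting fixed point, or every unstable manifold contains infinitely
many attracted disks bounded by Jordan curves of the Julia set.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
By a {\sf H\'enon map} we mean a finite composition $f$ of automorphisms
of $\C^{2}$ of the form $(z,w)\mapsto(p(z)-aw,z)$, where $a\neq0$ and $p$
is a polynomial of degree at least two. Every polynomial automorphism of
$\C^{2}$ with positive entropy is conjugate to such a map \cite{FM}. We
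write $d\geq2$ for the degree of $f$. The Jacobian determinant $\Jac f$
is constant. After passing to the inverse if necessary, we assume
throughout that
\[
|\Jac f|\leq1,
\]
and we call $f$ {\sf dissipative} when the inequality is strict.

Let $K^{+}$ and $K^{-}$ be the sets of points with bounded forward,
respectively backward, orbit. Put $J^{\pm}=\partial K^{\pm}$ and
$U^{+}=\C^{2}\setminus K^{+}$. The open set $U^{+}$ is connected, being
the increasing union of the preimages of $\{|z|>\max(|w|,R)\}$ for large
$R$. The {\sf Julia set} is $J=J^{+}\cap J^{-}$. It is compact, infinite
and invariant, and $f$ is called {\sf hyperbolic} if $J$ is a hyperbolic
set. The subject of this paper is the relation between the connectivity
of $J$ and the presence of attracting cycles.

\subsection{Hyperbolic maps}\label{ssec:hyp}
The basic theory is due to Bedford and Smillie. We write $W^{s}(x)$ and
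$W^{u}(x)$ for the stable and unstable manifolds of $x\in J$.

\begin{theoremA}[\cite{BS1}, \cite{BS2}]
Let $f$ be a hyperbolic H\'enon map with $|\Jac f|\leq1$.
\begin{enumerate}
\item The interior of $K^{+}$ is the union of the basins of finitely many
attracting cycles (possibly none), and $K^{-}=J^{-}$.
\item The set $J$ has local product structure. The stable manifolds of
its points form a lamination of $J^{+}$. Their unstable manifolds are
injectively immersed copies of $\C$ contained in $J^{-}$.
\item There are saddle periodic points in $J$. For any such point $q$,
the closure of $W^{s}(q)$ is $J^{+}$ and the closure of $W^{u}(q)$ is
$J^{-}$.
\end{enumerate}
\end{theoremA}

An unstable manifold will always carry its own topology, that of $\C$. A
subset of it is {\sf bounded} if it is relatively compact in this
topology. On compact subsets of $W^{u}(x)$, this topology agrees with the
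one induced by $\C^{2}$. The closed subset
\[
J^{u}(x)=J\cap W^{u}(x)=J^{+}\cap W^{u}(x)
\]
of $W^{u}(x)$ is the {\sf slice} through $x$.

We use the following standard consequences of hyperbolicity and of
Theorem~A(2); see \cite{KH} for the general theory. The first two hold
for every small $\varepsilon>0$, and we fix one such $\varepsilon$.
\begin{enumerate}
\item[(H1)] (Expansivity.) If $x,y\in J$ and
$|f^{n}(x)-f^{n}(y)|\leq2\varepsilon$ for all $n\in\Z$, then $x=y$.
\item[(H2)] If $x\in J$, $y\in\C^{2}$ and
$|f^{-n}(x)-f^{-n}(y)|\leq\varepsilon$ for all $n\geq0$, then $y$ lies in
the local unstable manifold $W^{u}_{\loc}(x)$, which is an embedded disk.
\item[(H3)] If $x,y\in J$ and $y\in W^{s}(x)$, then the stable holonomy
is a homeomorphism from a neighborhood of $x$ in $J^{u}(x)$ onto a
neighborhood of $y$ in $J^{u}(y)$, taking $x$ to $y$.
\item[(H4)] Each $x\in J$ has an open neighborhood in $J^{+}$
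homeomorphic to $N\times\D$. Here $\D$ is the unit disk and $N$ is an
open neighborhood of $x$ in $J^{u}(x)$.
\end{enumerate}

\subsection{The external semiconjugation}\label{ssec:ext}
The {\sf solenoid} is the compact abelian group
\[
\Sigma=\{s=(s_{0},s_{1},\dots):\ s_{j}\in\R/\Z,\ d\,s_{j+1}=s_{j}\}.
\]
We give it a translation-invariant metric. Multiplication by $d$ is an
automorphism $\sigma$ of $\Sigma$. The homomorphism
$t\mapsto(t,t/d,t/d^{2},\dots)$ from $\R$ to $\Sigma$ is continuous and
injective, with dense image. We use it to give a meaning to $s+t$ for
$s\in\Sigma$ and $t\in\R$. Thus $\sigma(s+t)=\sigma s+dt$.

When $|\Jac f|\leq1$, the set $J$ is connected if and only if $f$ is
unstably connected in the sense of \cite{BS6}. For hyperbolic maps with
this property, Bedford and Smillie showed that the external rays are
parametrized by the solenoid and land continuously on $J$.

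\begin{theoremB}[\cite{BS6}, \cite{BS7}]
Let $f$ be a hyperbolic H\'enon map with $|\Jac f|\leq1$ and $J$
connected. There is a continuous map
$\Psi:\Sigma\times[0,\infty)\to J^{-}$ such that
\[
f(\Psi(s,r))=\Psi(\sigma s,dr).
\]
It maps $\Sigma\times(0,\infty)$ homeomorphically onto $J^{-}\cap U^{+}$,
and $\psi=\Psi(\cdot,0)$ maps $\Sigma$ onto $J$.
\end{theoremB}

We call $\psi$ the {\sf external semiconjugation}. It satisfies
$f\circ\psi=\psi\circ\sigma$.

\subsection{Existence questions}\label{ssec:questions}
A hyperbolic polynomial in one variable with connected Julia set has an
attracting cycle in $\C$. Indeed, its critical points do not escape, so
they converge to such cycles. In particular its Julia set is never a
dendrite. A H\'enon map has no critical points, so this argument is not
available.

\begin{question}\label{q:sink}
Must a dissipative hyperbolic H\'enon map with connected Julia set have
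an attracting cycle?
\end{question}

\begin{question}\label{q:shape}
How are the identifications made by $\psi$ reflected in the attracting
basins?
\end{question}

For small perturbations of hyperbolic polynomials, the answers follow from
the work of Hubbard and Oberste-Vorth \cite{HO} and of Forn\ae ss and
Sibony \cite{FS}. In general, Question~\ref{q:sink} is the connected case
of a problem raised by Dujardin: is the Julia set of a dissipative
hyperbolic map without attracting cycles a Cantor set? See \cite{Du} and
\cite{DL} for this circle of questions.

The closest result known to us is due to Dujardin and Lyubich \cite{DL}.
They describe the components of disconnected hyperbolic Julia sets when
$|\Jac f|\leq d^{-2}$. They also show that every non-trivial periodic
component of $K^{+}\cap K^{-}$ contains an attracting point, under an
additional hypothesis which they call non-divergence of holonomy. The
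idea of continuing the stable holonomy along a slice that has no loops
comes from their work.

We answer Question~\ref{q:sink} in the affirmative, with no further
hypothesis on the Jacobian or on the holonomy, and we answer
Question~\ref{q:shape} by a dichotomy. The method is to compare $\psi$
with its translates. If the slices have no loops, then along each line of
the solenoid a small transverse translate of $\psi$ factors through
$\psi$. This forces $\psi$ to be injective on those lines, and then
$J^{+}$ is a topological hypersurface which separates $\C^{2}$.
Disconnected Julia sets are not treated here.

\section{Properties of the external semiconjugation}\label{sec:prop}
In this section, and in Sections \ref{sec:factor}--\ref{sec:proofs}, $f$
is hyperbolic and $J$ is connected.

\subsection{Contours}\label{ssec:contours}
Let $\Hh$ be the upper half-plane and $\overline{\Hh}=\Hh\cup\R$. For
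$s\in\Sigma$ define $c_{s}:\overline{\Hh}\to\C^{2}$ and $\ell_{s}:\R\to J$
by
\[
c_{s}(t+ir)=\Psi(s+t,r),\qquad \ell_{s}(t)=c_{s}(t)=\psi(s+t).
\]
Then
\begin{equation}\label{eq:equiv}
f^{n}(c_{s}(z))=c_{\sigma^{n}s}(d^{n}z)\qquad(n\in\Z).
\end{equation}

\begin{definition}\label{def:pinch}
The curves $\ell_{s}$ are the {\sf contours} of $f$. A {\sf pinch} of
$\ell_{s}$ is a pair $(a,b)$ of real numbers with $a<b$ and
$\ell_{s}(a)=\ell_{s}(b)$.
\end{definition}

\begin{lemma}\label{lem:leaf}
The map $c_{s}$ is a continuous map from $\overline{\Hh}$ to
$W^{u}(\psi(s))$. It sends $\Hh$ homeomorphically onto an open subset of
$W^{u}(\psi(s))$ contained in $U^{+}$. The sets $c_{s}(\Hh)$ and
$c_{s'}(\Hh)$ are disjoint unless $s'\in s+\R$. Moreover, every slice is
the union of countably many sets $\ell_{s}(\R)$.
\end{lemma}

\begin{proof}
Let $x=\psi(s)$ and let $Q\subset\overline{\Hh}$ be compact. By
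(\ref{eq:equiv}) and the uniform continuity of $\Psi$ on
$\Sigma\times[0,1]$,
\begin{equation}\label{eq:shrink}
\sup_{z\in Q}|f^{-n}(c_{s}(z))-f^{-n}(x)|\longrightarrow0
\qquad(n\to+\infty).
\end{equation}
By (H2), $f^{-n}(c_{s}(Q))$ lies in the embedded disk
$W^{u}_{\loc}(f^{-n}(x))$ for large $n$. This proves the first statement.

The injectivity on $\Hh$ and the disjointness follow from the injectivity
of $\Psi$ on $\Sigma\times(0,\infty)$. By invariance of domain,
$c_{s}:\Hh\to W^{u}(x)$ is an open map.

Finally, every point of a slice $J^{u}(y)$ has the form $\psi(s)$, and
then $c_{s}$ takes its values in $W^{u}(y)$. A plane contains only
countably many disjoint non-empty open sets, so only countably many
cosets $s+\R$ occur.
\end{proof}

\begin{lemma}\label{lem:nonconst}
A contour is not constant on any non-degenerate interval, nor on any
progression $a+T\Z$ with $T>0$.
\end{lemma}

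\begin{proof}
If $\ell_{s}$ is constant on $E\subset\R$, then $\psi$ is constant on
$\sigma^{n}s+d^{n}E$ for every $n\in\Z$. Given $\delta>0$, this set is
$\delta$-dense in $\Sigma$ for a suitable $n$: take $n$ large and positive
if $E$ is an interval, and large and negative if $E$ is a progression. By
uniform continuity $\psi$ is constant, whereas $J=\psi(\Sigma)$ is
infinite.
\end{proof}

\begin{lemma}\label{lem:pinch}
Let $(a,b)$ be a pinch of $\ell_{s}$, and let $C\subset\overline{\Hh}$ be
the semicircle with endpoints $a$ and $b$. Then $\Gamma=c_{s}(C)$ is a
Jordan curve in $W^{u}(\psi(s))$ which meets $K^{+}$ only at
$\ell_{s}(a)$. Furthermore:
\begin{enumerate}
\item[(a)] If $(a',b')$ is a pinch of $\ell_{s}$ with $a<a'<b<b'$, then
$\ell_{s}(a')=\ell_{s}(a)$.
\item[(b)] The open disk bounded by $\Gamma$ contains a point of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{lem:leaf}. Let $P_{0}$ and
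$P_{1}$ be the bounded and unbounded components of $\Hh\setminus C$. The
open set $c_{s}(\Hh)$ contains a point of $\Gamma$. By the Jordan curve
theorem it therefore meets both components of
$W^{u}(\psi(s))\setminus\Gamma$. Since
$c_{s}(\Hh)\setminus\Gamma=c_{s}(P_{0})\cup c_{s}(P_{1})$, the connected
sets $c_{s}(P_{0})$ and $c_{s}(P_{1})$ lie on opposite sides of $\Gamma$.

In (a) we have $a'\in\overline{P_{0}}$ and $b'\in\overline{P_{1}}$. So the
point $\ell_{s}(a')=\ell_{s}(b')$ is in the closure of both sides, and
hence on $\Gamma$. As it belongs to $J$, it equals $\ell_{s}(a)$.

For (b), let $P_{j}$ be the component that is mapped into the disk. Its
boundary contains a real interval. By Lemma~\ref{lem:nonconst}, this
interval contains some $t$ with $\ell_{s}(t)\neq\ell_{s}(a)$. The point
$\ell_{s}(t)\in J$ lies in the closed disk and not on $\Gamma$.
\end{proof}

\subsection{Small translations}\label{ssec:transl}
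The closed subgroups $\{u\in\Sigma:u_{k}=0\}$ are mapped into themselves
by $\sigma$, and they shrink to $0$ as $k\to\infty$. Fix $k$ so large that
the subgroup
\[
Z=\{u\in\Sigma:u_{k}=0\}
\]
satisfies $|\psi(s+u)-\psi(s)|\leq\varepsilon$ for all $s\in\Sigma$ and
$u\in Z$. Fix also $\eta>0$ such that
$|\psi(s+t)-\psi(s)|\leq\varepsilon$ for all $s\in\Sigma$ and all real $t$
with $|t|\leq\eta$. Since $f\circ\psi=\psi\circ\sigma$, we get, for all
$s\in\Sigma$ and $n\geq0$,
\begin{align}
|f^{n}(\psi(s+u))-f^{n}(\psi(s))|&\leq\varepsilon
&&(u\in Z),\label{eq:fwd}\\
|f^{-n}(\psi(s+t))-f^{-n}(\psi(s))|&\leq\varepsilon
&&(|t|\leq\eta).\label{eq:bwd}
\end{align}
From now on we put $T=d^{k}$. The real numbers $T$ and $-T$ define
elements of $Z$.

The next lemma says that every piece of a contour has small copies near
every point of $J$.

\begin{lemma}\label{lem:copies}
Let $s,s'\in\Sigma$ and let $I\subset\R$ be a compact interval. There are
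increasing affine maps $A_{n}:\R\to\R$, tending to $0$ uniformly on $I$,
such that for $t,t'\in I$,
\[
\ell_{s}(t)=\ell_{s}(t')\iff
\ell_{s'}(A_{n}(t))=\ell_{s'}(A_{n}(t')).
\]
In particular, $\ell_{s'}(A_{n}(I))$ is homeomorphic to $\ell_{s}(I)$.
\end{lemma}

\begin{proof}
We first show that for $v\in\Sigma$, $u\in Z$ and $|t-t'|\leq\eta$,
\begin{equation}\label{eq:local}
\psi(v+t)=\psi(v+t')\iff\psi(v+u+t)=\psi(v+u+t').
\end{equation}
Assume the equality on the left. By (\ref{eq:fwd}), the forward orbits of
the two points on the right stay within $2\varepsilon$ of each other. By
(\ref{eq:bwd}), their backward orbits stay within $\varepsilon$. So the
points coincide, by (H1). For the converse, use $-u$.

Choose $m$ with $d^{-m}|I|\leq\eta$ and put $v=\sigma^{-m}s$. As $t$ runs
through $[0,T)$, the $k$-th coordinate of $\sigma^{n}s'+t$ runs through
$\R/\Z$. So there are $t_{n}\in[0,T)$ and $u^{(n)}\in Z$ with
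$\sigma^{n}s'+t_{n}=v+u^{(n)}$. Let $A_{n}(t)=d^{-n}(t_{n}+d^{-m}t)$. Then
\[
f^{-m}(\ell_{s}(t))=\psi(v+d^{-m}t),\qquad
f^{n}(\ell_{s'}(A_{n}(t)))=\psi(v+u^{(n)}+d^{-m}t),
\]
and (\ref{eq:local}) gives the equivalence. The two sets in the last
statement are quotients of $I$ by the same relation.
\end{proof}

\begin{lemma}\label{lem:dense}
For every $y\in J$, the set $W^{s}(y)\cap J$ is dense in $J$.
\end{lemma}

\begin{proof}
Write $y=\psi(s)$. If $t\in\Z[1/d]$, then $d^{n}t\to0$ in $\Sigma$ as
$n\to+\infty$, so $\psi(s+t)\in W^{s}(y)$. The set $s+\Z[1/d]$ is dense in
$\Sigma$.
\end{proof}

\subsection{Basins in unstable manifolds}\label{ssec:basins}
The following two facts are well known. We include the short proofs.

\begin{lemma}\label{lem:disk}
If $\Gamma\subset J^{u}(x)$ is a Jordan curve, then the open disk
$D\subset W^{u}(x)$ bounded by $\Gamma$ is a component of
$W^{u}(x)\cap\Int K^{+}$. In particular, $f$ has an attracting cycle.
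\end{lemma}

\begin{proof}
The iterates $f^{n}$, $n\geq0$, are uniformly bounded on $\Gamma$. By the
maximum principle they are uniformly bounded on $D$, so $D\subset K^{+}$.
By Cauchy's estimate, their derivatives along $D$ are bounded at each
point of $D$. At a point of $J$ these derivatives would grow
exponentially. Hence $D$ misses $J^{u}(x)=J^{+}\cap W^{u}(x)$, and
$D\subset\Int K^{+}$. It is a component because its boundary lies in
$J^{+}$. The last statement follows from Theorem~A(1).
\end{proof}

\begin{lemma}\label{lem:meets}
Let $\cB$ be the basin of an attracting cycle and let $x\in J$. Every
neighborhood of $x$ in $W^{u}(x)$ meets $\cB$.
\end{lemma}

\begin{proof}
Let $q$ be a saddle point. The cycle lies in $K^{-}=J^{-}$, so $W^{u}(q)$
meets $\cB$ by Theorem~A(3). Let $D\subset W^{u}(x)$ be a disk about $x$.
By Lemma~\ref{lem:dense} and the local product structure, $W^{s}(q)$
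crosses $D$ transversally. By the inclination lemma, the forward images
of $D$ accumulate at every point of $W^{u}(q)$. So one of them meets the
open set $\cB$, and hence so does $D$.
\end{proof}

\section{Main results}\label{sec:main}
Our first theorem answers Question~\ref{q:sink}.

\begin{theorem}\label{thm:sink}
Let $f$ be a hyperbolic H\'enon map with $|\Jac f|\leq1$. If $J$ is
connected, then $f$ has an attracting cycle.
\end{theorem}

The conclusion forces $|\Jac f|<1$. So the theorem contains the fact,
known from \cite{BS7}, that a volume preserving hyperbolic map has a
disconnected Julia set. When $|\Jac f|>1$, the theorem applies to the
inverse and gives a repelling cycle.

The second theorem answers Question~\ref{q:shape}.

\begin{theorem}\label{thm:dich}
Let $f$ be a hyperbolic H\'enon map with $|\Jac f|\leq1$ and $J$
connected. The following are equivalent:
\begin{enumerate}
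\item[(a)] $\psi:\Sigma\to J$ is a homeomorphism.
\item[(b)] Every contour is injective.
\item[(c)] $J$ contains no Jordan curve.
\item[(d)] $J^{+}$ is a topological manifold.
\item[(e)] For every $x\in J$, the set $W^{u}(x)\cap\Int K^{+}$ has no
bounded component.
\end{enumerate}
When these conditions hold, $\Int K^{+}$ is the basin of a single
attracting fixed point.

When they fail, every $x\in J$ is the limit in $W^{u}(x)$ of a sequence of
disks which lie in $\Int K^{+}$ and are bounded by Jordan curves of $J$.
Moreover, for every attracting basin $\cB$, some sequence of bounded
components of $W^{u}(x)\cap\cB$ converges to $x$.
\end{theorem}

\begin{remark}
Both cases occur. Consider $(z,w)\mapsto(z^{2}+c-aw,z)$ with $a\neq0$
small. For $c=0$ the Julia set is a solenoid. For $c=-1$ it is connected
and there is an attracting cycle of period two. See \cite{HO} and
\cite{FS}.
\end{remark}

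\begin{corollary}\label{cor:lyap}
Let $f$ be a hyperbolic H\'enon map with $|\Jac f|\leq1$ and no attracting
cycle. Then $J$ is disconnected, and the positive Lyapunov exponent of the
measure of maximal entropy is strictly larger than $\log d$.
\end{corollary}

Both theorems rest on the following factorization. It extends the forward
implication in (\ref{eq:local}) to intervals of arbitrary length, with the
same subgroup $Z$.

\begin{proposition}\label{prop:factor}
Let $f$ be as in Theorem~\ref{thm:dich}, let $s\in\Sigma$, and let
$I\subset\R$ be a compact interval such that $\ell_{s}(I)$ contains no
Jordan curve. For every $u\in Z$ there is a continuous map
$F:\ell_{s}(I)\to J$ such that
\[
\ell_{s+u}=F\circ\ell_{s}\qquad\text{on }I.
\]
\end{proposition}

\section{The factorization}\label{sec:factor}
In this section we prove Proposition~\ref{prop:factor} and apply it to
contours with a pinch. Injective contours are treated in
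Section~\ref{sec:inj}, and the theorems are proved in
Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:top}
Let $p:Y\to X$ be a continuous, locally injective map between metric
spaces. If $Y$ is path connected and $X$ contains no Jordan curve, then
$p$ is injective.
\end{lemma}

\begin{proof}
Suppose that two distinct points of $Y$ have the same image. A path
connected metric space is arcwise connected, so they are joined by an
injective path $\alpha:[0,1]\to Y$. The path $\beta=p\circ\alpha$ is
locally injective and $\beta(0)=\beta(1)$. By compactness there is
$\delta>0$ such that $\beta(t)\neq\beta(t')$ whenever $0<t'-t<\delta$. So
the set of pairs $t<t'$ with $\beta(t)=\beta(t')$ is compact and
non-empty. For a pair which minimizes $t'-t$, the restriction of $\beta$
to $[t,t']$ is a Jordan curve in $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
Put $X=\ell_{s}(I)$, $X'=\ell_{s+u}(I)$ and
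\[
Y=\{(\ell_{s}(t),\ell_{s+u}(t)):t\in I\}\subset X\times X'.
\]
The set $Y$ is compact and path connected. We claim that the first
projection $p:Y\to X$ is locally injective.

By (\ref{eq:shrink}), there is $n_{0}$ such that
$\diam f^{-n}(X')\leq2\varepsilon$ for $n\geq n_{0}$. The finitely many
maps $f^{-n}$ with $0\leq n<n_{0}$ are uniformly continuous on $X'$. Hence
there is $\delta>0$ such that
\begin{equation}\label{eq:past}
|f^{-n}(y)-f^{-n}(y')|\leq2\varepsilon\qquad\text{for all }n\geq0,
\end{equation}
whenever $y,y'\in X'$ and $|y-y'|<\delta$.

Now let $(x,y)$ and $(x,y')$ be points of $Y$ with $|y-y'|<\delta$. By
(\ref{eq:fwd}), the forward orbits of $y$ and $y'$ both stay within
$\varepsilon$ of the forward orbit of $x$. Together with (\ref{eq:past}),
this gives $|f^{n}(y)-f^{n}(y')|\leq2\varepsilon$ for all $n\in\Z$. By
(H1), $y=y'$, and the claim follows.

By Lemma~\ref{lem:top}, $p$ is injective. It is therefore a homeomorphism
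onto $X$, and $Y$ is the graph of the required map $F$.
\end{proof}

\begin{proposition}\label{prop:loop}
If some contour has a pinch, then $\ell_{s}(I)$ contains a Jordan curve
for some $s\in\Sigma$ and some compact interval $I$.
\end{proposition}

\begin{proof}
Assume that there is no such curve, and let $(a,b)$ be a pinch of
$\ell_{s}$. By (\ref{eq:equiv}), $(d^{n}a,d^{n}b)$ is a pinch of
$\ell_{\sigma^{n}s}$. So we may suppose that $b-a>T$.

Apply Proposition~\ref{prop:factor} with $I=[a,b]$ and $u=\pm T$. Since
$\ell_{s\pm T}(t)=\ell_{s}(t\pm T)$, the pairs $(a+T,b+T)$ and $(a-T,b-T)$
are pinches of the same contour $\ell_{s}$. By induction, $(a+jT,b+jT)$ is
a pinch of $\ell_{s}$ for every $j\in\Z$.

Because $b-a>T$, consecutive pinches in this sequence are linked:
\[
a+jT<a+(j+1)T<b+jT<b+(j+1)T.
\]
By Lemma~\ref{lem:pinch}(a), $\ell_{s}(a+jT)=\ell_{s}(a+(j+1)T)$ for every
$j$. So $\ell_{s}$ is constant on $a+T\Z$, which contradicts
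Lemma~\ref{lem:nonconst}.
\end{proof}

\section{The case of injective contours}\label{sec:inj}

\begin{lemma}\label{lem:line}
If every contour is injective, then every slice is a one-dimensional
topological manifold without boundary.
\end{lemma}

\begin{proof}
Call $x\in J$ {\sf regular} if it has an open neighborhood in $J^{u}(x)$
homeomorphic to $\R$.

A slice is a closed subset of a plane, and by Lemma~\ref{lem:leaf} it is a
countable union of arcs $\ell_{s}([-n,n])$. By Baire's theorem, one of
these arcs contains a non-empty open subset $V$ of the slice. The set $V$
contains an open subarc, and this subarc is open in the slice. So there is
a regular point $x$.

If $y\in J$ is close to $x$, then by the local product structure
$W^{s}(y)$ contains a point of $J^{u}(x)$ close to $x$ in that slice. This
point is regular, and so is $y$, by (H3). Thus the regular points contain
a neighborhood of $x$ in $J$.

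By Lemma~\ref{lem:dense}, the stable manifold of every point of $J$ meets
this neighborhood. A second use of (H3) shows that every point of $J$ is
regular.
\end{proof}

\begin{proposition}\label{prop:solenoid}
Suppose that every contour is injective. Then $J^{+}$ is a topological
$3$-manifold, $\Int K^{+}$ is the basin of a single attracting fixed
point, and $\psi$ is a homeomorphism.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:line} and (H4), an open neighborhood of $J$ in $J^{+}$
is a $3$-manifold without boundary. By Theorem~A(2), every forward orbit
in $J^{+}$ enters this neighborhood. Hence all of $J^{+}$ is a
$3$-manifold without boundary. It is a closed subset of $\C^{2}=\R^{4}$,
and it is connected by Theorem~A(3). Alexander duality and Poincar\'e
duality (see \cite[Chapter VIII]{Do}) give
\[
\widetilde H_{0}(\C^{2}\setminus J^{+};\Z/2)\cong
H^{3}_{c}(J^{+};\Z/2)\cong\Z/2 .
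\]
So $\C^{2}\setminus J^{+}$ has exactly two components. This set is the
disjoint union of the open sets $U^{+}$ and $\Int K^{+}$, and $U^{+}$ is
non-empty and connected. Therefore $\Int K^{+}$ is non-empty and
connected. By Theorem~A(1), it is the basin of one attracting cycle, and
connectedness forces the period to be one.

It remains to show that $\psi$ is injective. Suppose that
$\psi(s)=\psi(s')=x$ with $s\neq s'$. Since $\ell_{s}$ is injective,
$s'\notin s+\R$. The maps $\ell_{s}$ and $\ell_{s'}$ are continuous
injections of $\R$ into the $1$-manifold $J^{u}(x)$, so they are open
embeddings. Hence $h=\ell_{s'}^{-1}\circ\ell_{s}$ is defined, continuous
and injective on an open interval $I$ containing $0$. Define
$e:I\times\R\to W^{u}(x)$ by
\[
e(t,r)=\begin{cases}
c_{s}(t+ir),& r\geq0,\\
c_{s'}(h(t)-ir),& r\leq0.
\end{cases}
\]
By Lemma~\ref{lem:leaf}, $e$ is continuous and injective. By invariance of
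domain, its image is a neighborhood of $x$ in $W^{u}(x)$. This image lies
in $J\cup U^{+}$, so it misses the basin found above. That contradicts
Lemma~\ref{lem:meets}.
\end{proof}

\section{Attracting cycles for connected Julia sets}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:sink}]
If every contour is injective, Proposition~\ref{prop:solenoid} gives an
attracting fixed point. Otherwise, by Proposition~\ref{prop:loop}, some
set $\ell_{s}(I)$ contains a Jordan curve. By Lemma~\ref{lem:leaf},
$\ell_{s}(I)$ is a compact subset of a slice. So Lemma~\ref{lem:disk}
gives an attracting cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
The solenoid contains no Jordan curve, so (a) implies (c). By
Proposition~\ref{prop:loop}, (c) implies (b). By
Proposition~\ref{prop:solenoid}, (b) implies (a), (d), and the statement
about the fixed point.

Assume next that (b) and (c) hold. By Lemma~\ref{lem:line}, each slice is
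a $1$-manifold, and none of its components is a circle. A compact subset
of a slice therefore lies in a finite union $E$ of disjoint arcs of that
slice, and $W^{u}(x)\setminus E$ is connected. The boundary of a bounded
component of $W^{u}(x)\cap\Int K^{+}$ would be a compact subset of
$J^{u}(x)$, and the corresponding set $E$ would separate that component
from infinity. Hence there is no such component, and (e) holds.

Now assume that (b) fails, and let $x=\psi(s')$ be any point of $J$. By
Proposition~\ref{prop:loop} and Lemma~\ref{lem:copies}, there are Jordan
curves
\[
\Gamma_{n}\subset\ell_{s'}(A_{n}(I))\subset J^{u}(x).
\]
By Lemma~\ref{lem:leaf} they converge to $x$ in the plane $W^{u}(x)$, and
so do the disks $D_{n}$ that they bound. By Lemma~\ref{lem:disk}, each
$D_{n}$ is a component of $W^{u}(x)\cap\Int K^{+}$. So (e) fails.

Since $D_{n}$ misses $J^{u}(x)$, the curve $\Gamma_{n}$ is not
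null-homotopic in $J^{u}(x)$. In the chart $N\times\D$ of (H4), the loops
$\Gamma_{n}\times\{0\}$ therefore converge to a point and are not
null-homotopic. This cannot happen in a manifold, so (d) fails.

Finally, let $\cB$ be an attracting basin, still assuming that (b) fails.
By Lemma~\ref{lem:copies}, $\ell_{s'}$ has pinches $(a_{n},b_{n})$ with
$a_{n},b_{n}\to0$. The Jordan curves associated with them in
Lemma~\ref{lem:pinch} converge to $x$ and are disjoint from $\cB$. Each
encloses a point of $J$, and hence a point of $\cB$ by
Lemma~\ref{lem:meets}. So each encloses a component of $W^{u}(x)\cap\cB$,
and these components converge to $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lyap}]
The first statement is the contrapositive of Theorem~\ref{thm:sink}. By
\cite{BS6}, the positive exponent is at least $\log d$, with equality
exactly when $f$ is unstably connected. For $|\Jac f|\leq1$, this is
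equivalent to the connectedness of $J$.
\end{proof}

\end{document}
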